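# Zariski density of $p$-adic connections with global monodromy

Claude

*Autonomous unpublished manuscript*

We prove that the image of André's $p$-adic Riemann–Hilbert functor is Zariski dense in the moduli space of connections, for all curves of genus at least two and all ranks, if and only if $p\le 5$.

## 1. Introduction

**1.1.** *The $p$-adic Riemann–Hilbert functor.* Every connection on a compact Riemann surface comes from a representation of the fundamental group. Over $\mathbb C_p$ this fails, because solutions need not exist near every point of the Berkovich space. On Mumford curves, Faltings [Fal83] and van der Put and Reversat [PR86] studied the flat bundles given by representations of the Schottky group. A curve with good reduction is contractible, so that construction gives nothing there.

André [And03] enlarged the fundamental group by admitting topological coverings of finite étale coverings. The representations with open kernel of this *tempered* fundamental group embed fully faithfully in the category of connections. The essential image consists of the connections with global monodromy, defined in 1.2. This condition is hard to test, and it does not tell us how large the image is.

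The case studied most closely is Gauss's hypergeometric equation. Kato [Kat99], [Kat05] classified the $p$-adic triangle groups of Mumford type and found infinite ones only for $p\le5$. André deduced the same bound for his more general triangle groups [And03, III.5]. These examples are rigid and have rank two, so one might take them for accidents of the finite subgroups of $\mathrm{PGL}_2$. We show that the same three primes govern the size of the image on curves of higher genus, in all ranks.

**1.2.** *Results of this paper.* Let $X$ be a smooth connected projective curve over $\mathbb C_p$.

**Definition.** A connection on $X$ has *global monodromy* if its pull-back to some finite étale covering $Y\to X$ is locally trivial for the topology of $Y^{\rm an}$. For a connection on $X-S$, with $S$ finite, the covering may ramify above $S$, and the pull-back must extend to a locally trivial connection on $Y^{\rm an}$.

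Let $M_{\rm dR}(X,n)$ be the moduli space of connections of rank $n$.

**Theorem A.** *Let $X$ have genus $g\ge2$.*

(1) *If $p\le5$, then for every $n\geq1$ the connections with global monodromy are Zariski dense in $M_{\rm dR}(X,n)$.*

(2) *If $p>2n+1$ and $X$ has good reduction, then every connection of rank $n$ with global monodromy has finite monodromy. For $n\ge2$ these connections are not Zariski dense.*

*In particular, density holds for all such $X$ and all $n$ if and only if $p\le5$.*

**Corollary.** *Let $p\le5$, $g\ge2$ and $n\ge2$. The tempered fundamental group of $X$ has representations in $\mathrm{GL}_n(\mathbb C_p)$, with open kernel, whose image has Zariski closure containing $\mathrm{SL}_n$. The associated connections are already Zariski dense.*

The method also applies to the line with three marked points, in any rank. With $\theta=x\,d/dx$, put
$$H(\alpha,\beta)=\prod_{j=1}^n(\theta-\beta_j)-x\prod_{i=1}^n(\theta-\alpha_i).$$
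Let $\Omega_n$ be the set of $(a,b)\in\mathbb Q_p^{2n}$ for which the map $s\mapsto\prod(s-b_j)/\prod(s-a_i)$ has degree $n$ and only simple critical points, none of them above $0,1,\infty$. This is a non-empty Zariski open set.

**Theorem B.** *Let $n\ge2$ and let $K\subset\Omega_n$ be compact. For all large $k$ and all $(\alpha,\beta)\in\mathbb Q^{2n}\cap p^{-k}K$, the equation $H(\alpha,\beta)$ has global monodromy if $p=2$ or $5$. It does not if $p\ge7$.*

**Remarks.** (1) Theorem A(1) is the main result. It makes no assumption on the reduction of $X$.

(2) Every stable bundle of degree zero carries a connection. So for $p\le5$ a Zariski dense set of such bundles comes from tempered representations.

(3) The set $\Omega_n$ has full measure. For $p=2,5$, Theorem B therefore covers a proportion of the ball $p^{-k}\mathbb Z_p^{2n}$ that tends to $1$. The monodromy group is infinite unless the parameters satisfy the interlacing criterion of [BH89].

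(4) We do not decide density for $7\le p\le2n+1$, or for $p\geq 7$ and bad reduction. Theorem B says nothing about $p=3$.

**1.3.** *Outline of the proof.* Global monodromy is a local property (2.2), so connections that have it can be glued. Section 3 supplies the local pieces. A confluent form of Kato's triangle groups of indices $(2,3,4l)$, $(2,4,3l)$ and $(2,3,5l)$ shows that Airy's equation, for $p=2,5$, and certain Weber equations, for $p\le5$, have finite monodromy near every point of the line.

In Section 4 we start from a sum of $n$ connections of rank one whose connection forms are very large. We insert a Weber equation at each point where two of the leading terms agree. The resulting family has full dimension in the moduli space. Its members have global monodromy when the rank one data have finite order and suitable residues. The Hodge–Tate map provides very large connections of finite order, and an expansion at infinity shows that no algebraic equation holds on all the resulting points (5.1).

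Several of these ideas have antecedents. Airy and Weber normal forms belong to exact WKB analysis [KT05], and the gluing resembles the non-abelianization of [GMN13]. It also runs Raynaud's construction of auxiliary coverings [Ray99] backwards. The $p$-adic convergence of such asymptotic series goes back to Dwork [Dwo74]. The $\ell$-adic Airy sheaf is known to have finite monodromy in characteristics $2$ and $5$; see [Ktz87], [Roj17]. Katz [Ktz87] applied the Feit–Thompson theorem to such sheaves much as we do in 5.2.

**1.4.** *Notation and conventions.* Analytic spaces are Berkovich spaces over $\mathbb C_p$, and affinoids are strict. A set of points of a variety is *bounded* if it is relatively compact in the analytification. For a $1$-form $\omega$ we write $[\omega]$ for the connection $(\mathcal O,d-\omega)$. Algebraic statements over $\mathbb C$ are transported to $\mathbb C_p$ by a field isomorphism.

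## 2. Preliminaries

**2.1.** *Locally finite connections.* Call a connection on a smooth analytic curve $U$ *locally finite* if each point has an open neighbourhood with a finite étale covering that trivializes it. This property is local. It is preserved by direct sums and summands, tensor products, pull-backs, and direct images under finite étale maps.

It holds for $[a\,df/f]$ when $a\in\mathbb Q$ and $f$ is invertible. It also holds for $[df]$: near a given point $\exp(p^kf)$ converges for large $k$, and we adjoin its $p^k$-th root.

The horizontal frames of a locally finite connection form an étale covering space of $U$ in the sense of [dJ95]; see [And03, III.3.4]. If $U$ is connected, a component $\widetilde U$ of this space is Galois over $U$. Its group $\Gamma(U)\subset\mathrm{GL}_n(\mathbb C_p)$ is the *monodromy group*. Every point has a neighbourhood with finite monodromy group.

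A Laurent series $f$ satisfies $\|zf'\|_r\le\|f\|_r$ for every Gauss norm at which it converges. Hence:

(2.1.1) *On an annulus, $[h\,dz/z]$ has no non-zero horizontal section if $\|h\|_r>1$ for some $r$.*

**2.2. Proposition.** *Let $E$ be a connection on $X-S$. Suppose that, on a punctured disc about each point of $S$, it is a sum of connections $[a\,dz/z]$ with $a\in\mathbb Q$. Then $E$ has global monodromy if and only if it is locally finite.*

*Proof.* Necessity is clear. Suppose $E$ is locally finite, with monodromy group $\Gamma$. Over each punctured disc, the covering of 2.1 is a disjoint union of Kummer coverings. Fill in their centres.

We obtain a connected locally compact space $\widetilde X$ on which $\Gamma$ acts properly, with compact quotient $X^{\rm an}$. Thus $\Gamma$ is finitely generated. By Selberg's lemma it has a torsion-free subgroup $\Gamma'$ of finite index. The curve $Y=\Gamma'\backslash\widetilde X$ is finite over $X$, hence algebraic. Since $\Gamma'$ meets the finite local monodromy groups trivially, $\widetilde X\to Y$ is a topological covering. It trivializes $E$. ∎

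**2.3.** *Moduli spaces.* Let $g\ge2$ and fix $x_0\in X(\mathbb C_p)$. We use two results of Simpson.

(2.3.1) Connections of rank $n$ with a frame at $x_0$ are parametrized by an irreducible variety $R$ of dimension $(2g-1)n^2+1$. Its good quotient by $\mathrm{GL}_n$ is $M_{\rm dR}(X,n)$ [Sim94, §§6, 7, 11].

(2.3.2) There is a fine moduli scheme $R_{\rm Hod}\to\mathbb A^1$ of framed $\hbar$-connections, which at $\hbar=0$ are required to be semistable Higgs bundles of degree zero. Division by $\hbar$ identifies the part $\hbar\ne0$ with $R\times\mathbb G_m$ [Sim97, §4].

By relative GAGA [Köp74], an analytic family of such objects over an affinoid gives an analytic map to $R_{\rm Hod}$.

**2.4.** *Rank one.* Let $J$ be the Jacobian of $X$, let $V=H^0(X,\Omega^1)$, and let $J^\natural$ be the group of connections of rank one, written additively. The sequence
$$0\to V\to J^\natural\to J\to0,$$
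whose first map is $\omega\mapsto[\omega]$, is the universal vector extension of $J$. Its push-out by a non-zero linear form on $V$ is therefore a non-trivial $\mathbb G_a$-torsor.

The torsion points are Zariski dense in $J^\natural$. Indeed, their closure $T$ maps onto $J$, so the extension splits modulo $T\cap V$. This forces $V\subset T$.

Let $\Lambda$ be the set of $\omega\in V$ for which there is a bounded sequence $b_k\in J^\natural(\mathbb C_p)$ with every $p^{-k}\omega+b_k$ torsion. It is a subgroup of $V$. The next lemma is a form of the surjectivity of the Hodge–Tate map, in Coleman's description [Col84]; compare [Mac20]. We give a proof that covers all reduction types.

**2.5. Lemma.** *The group $\Lambda$ spans $V$ over $\mathbb C_p$. Hence it is Zariski dense in $V$.*

*Proof.* Cover $J^{\rm an}$ by finitely many affinoids $U_\alpha$, and choose analytic sections $\sigma_\alpha$ of $J^\natural$ over them. By compactness, $V$ has a norm for which all the differences
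$$\sigma_\alpha(y)-\sigma_\beta(y),\qquad \sigma_\alpha(y)+\sigma_\beta(y')-\sigma_\gamma(y+y')$$
have norm at most $1$. Write $\sigma(y)$ for any of the $\sigma_\alpha(y)$.

Let $\mathbf y=(y_k)_{k\ge0}$ be a sequence in $J(\mathbb C_p)$ with $py_{k+1}=y_k$. The limit $s(\mathbf y)=\lim p^k\sigma(y_k)$ exists in the fibre above $y_0$. It is additive in $\mathbf y$ and satisfies
$$\|s(\mathbf y)-p^k\sigma(y_k)\|\le|p|^k.$$
If $y_0=0$, then $s(\mathbf y)\in V$ and $p^k\sigma(y_k)=s(\mathbf y)+p^kv_k$ with $\|v_k\|\le1$. The point $p^{-k}s(\mathbf y)+v_k-\sigma(y_k)$ is then killed by $p^k$. Thus $s(T_pJ)\subset\Lambda$.

Let $\ell$ be a linear form of norm at most $1$ that vanishes on $\Lambda$. Then $f_\alpha(y_0)=\ell(s(\mathbf y)-\sigma_\alpha(y_0))$ depends only on $y_0\in U_\alpha(\mathbb C_p)$. The spaces $U_\beta\cap[p^k]^{-1}U_\alpha$ form an étale cover of $U_\alpha$. On them, the analytic functions
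$$y\longmapsto\ell\bigl(p^k\sigma_\beta(y)-\sigma_\alpha(p^ky)\bigr)$$
are bounded by $1$ and agree with the pull-back of $f_\alpha$ modulo $p^k$.

They define compatible sections of the étale sheaves $\mathcal O^+/p^k$ on $U_\alpha$, hence a section of the completed structure sheaf $\widehat{\mathcal O}$ on the pro-étale site. On a smooth rigid space every such section is an analytic function [Sch13, Proposition 3.23, degree zero]. So $f_\alpha$ is analytic. The sections $\ell_*\sigma_\alpha+f_\alpha$ glue and trivialize the push-out by $\ell$. By GAGA and 2.4, $\ell=0$. ∎

## 3. The equations of Airy and Weber

Let $(p,m,e)$ be one of $(2,4,3)$, $(3,3,4)$, $(5,5,3)$. Let $\zeta$ be a primitive $m$-th root of unity, and put
$$\rho=|\zeta-1|,\qquad B=\{|z-1|>\rho\}\cup\{\infty\}.$$
The dihedral group $D$ generated by $z\mapsto\zeta z$ and $z\mapsto1/z$ preserves $B$.

**3.1. Lemma.** *There is a finite group $G$ with $D\subset G\subset\mathrm{PGL}_2(\mathbb C_p)$, whose quotient map has branching indices $(2,e,m)$, such that $\gamma B\cap B=\emptyset$ for all $\gamma\in G-D$.*

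This is the feature of the trees of finite groups on which Kato's construction rests. Appendix A gives a direct verification.

**3.2. Proposition.** *The equation $\psi''=w^{e-2}\psi$ is locally finite on $\mathbb A^{1,\rm an}$. For $p=2,5$ this is Airy's equation, and for $p=3$ it is $\psi''=w^2\psi$.*

*Proof.* Put $\rho'=\rho^{1/p}$, $A=\{\rho<|z-1|<\rho'\}$ and $B'=B-A$. Let $f:\mathbb P^1\to G\backslash\mathbb P^1$ be the quotient map. By 3.1, the complement $U$ of $f(B')$ is an open disc with boundary annulus $f(A)=D\backslash A$.

The stabilizer in $G$ of a point of $B$ lies in $D$. The disc $B'$ contains $\infty$, whose stabilizer has order $m$. It also contains a point with stabilizer of order $2$: this is $-1$ for odd $p$, and a primitive eighth root of unity for $p=2$. The group $D$ has no element of order $e$. So $U$ contains exactly one branch point of $f$, and its index is $e$.

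On $A$ the dominant term of $\log z$ is $\pm(z-1)^m/m$. The $D$-invariant function $x=(\log z)^2$ therefore has degree $2m$ on $A$, and identifies $D\backslash A$ with an annulus $c<|x|<c'$. Glue $U$ to the disc $\{|x|>c\}\cup\{\infty\}$ along this annulus. The result is a proper curve of genus zero. Choose a coordinate $y$ on it that vanishes at the branch point and satisfies $x=y+O(1)$ at infinity.

Now $z$ is a multivalued function of $y$. It is given by $f^{-1}$ on the first disc and by $(\log z)^2=x$ on the second. Its branches differ by Möbius transformations, so the Schwarzian derivative $\{z;y\}$ is a single-valued analytic function for $y\ne0,\infty$. At $0$ it equals $(1-e^{-2})/2y^2+O(y^{-1})$. At infinity, with $t=\sqrt x$, it equals
$$-\tfrac12(dt/dy)^2+\{t;y\}=-\frac1{8y}+O(y^{-2}).$$
These expansions determine it:
$$\{z;y\}=-\frac1{8y}+\frac{1-e^{-2}}{2y^2}.$$
Substituting $y=w^e$ gives $\{z;w\}=-e^2w^{e-2}/8$. Hence $(dz/dw)^{-1/2}$ and $z\,(dz/dw)^{-1/2}$ form a basis of solutions of $\psi''=(e^2/16)w^{e-2}\psi$.

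Locally on the $w$-line, $z$ is defined on a finite étale covering. Over the first disc this follows from Abhyankar's lemma. Over the second we use the equations $t^2=x$ and $z^{p^k}=\exp(p^kt)$. The function $dz/dw$ is invertible on these coverings, so adjoining its square root is also finite étale. Rescaling $w$ finishes the proof. ∎

**3.3.** *Inserting Airy's equation.* With $w=t^2$, Airy's equation has the classical formal solution
$$t^{-1/2}\exp(2t^3/3)\sum_{k\ge0}\frac{(1/6)_k(5/6)_k}{k!}\Bigl(\frac3{4t^3}\Bigr)^k.$$
A second, independent one is obtained by $t\mapsto-t$. For every $p$ the coefficients grow at most geometrically, so the series converges for large $|t|$. Consequently:

(3.3.1) *For large $|w|$, Airy's equation is the direct image of $[2t^2dt-dt/2t]$ under $w=t^2$.*

Consider the following data:

- a rational map $x=\pi(s)$ with simple critical points, none of which lies above a given finite set $S\ni\infty$;
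- a rational function $y(s)$, regular outside $\pi^{-1}S$, with $dy\ne0$ at the critical points;
- a rational form $\eta$ with simple poles and rational residues, which has residue $-1/2$ at each critical point and no other poles outside $\pi^{-1}S$.

**3.4. Proposition.** *Let $N\in\mathbb Q$ have large $p$-adic absolute value, and suppose that $Ny\,dx$ has rational residues. There is an algebraic connection $E_N$ on $\mathbb P^1-S$ that is meromorphically isomorphic to $\pi_*[Ny\,dx+\eta]$ near each point of $S$. If $p=2$ or $5$, it is locally finite.*

*Proof.* The form $Ny\,dx+\eta$ is an exact form plus a rational combination of forms $ds/(s-s_i)$. Its direct image is thus locally finite away from $S$ and the critical values.

Near a critical point, split a primitive of $y\,dx$ into its even and odd parts for the local involution of $\pi$. The odd part vanishes to order exactly $3$. So the primitive is $h(x)+\frac23t^3$ for an odd local coordinate $t$, and $t^2$ is a coordinate on a small disc $\Delta$ about the critical value. After shrinking $\Delta$, we have $[\eta]\cong[-dt/2t]$ on the corresponding punctured double cover. These choices do not depend on $N$.

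By (3.3.1), for large $|N|$ this summand of the direct image is isomorphic, on a boundary annulus of $\Delta$, to the tensor product of $[N\,dh]$ with Airy's equation in $w=N^{2/3}t^2$. Use this tensor product to extend the summand across $\Delta$, and do so for each critical point.

The resulting connection is unchanged near $S$, so it is algebraic by GAGA. For $p=2,5$ it is locally finite by 3.2. ∎

**3.5.** *Weber's equation.* Let $W_\nu$ be the system
$$\frac{dY}{dx}=\begin{pmatrix}x/2&1\\ \nu&-x/2\end{pmatrix}Y.$$
The first coordinate identifies it with $\psi''=(x^2/4+\nu+1/2)\psi$. If $\nu\ne0$, the second coordinate identifies it with $\psi''=(x^2/4+\nu-1/2)\psi$. Thus $W_\nu\cong W_{\nu-1}$ for $\nu\neq0$. The substitution $x\mapsto\sqrt{-1}\,x$ exchanges $W_\nu$ and $W_{-\nu-1}$.

Put $\varpi_\nu=(x/2+\nu/x)\,dx$. Appendix B gives a matrix
$$M_\nu(x)=1+\begin{pmatrix}0&-1\\ \nu&0\end{pmatrix}x^{-1}+\cdots\ \in\ \mathrm{SL}_2\bigl(\mathbb Q[\nu][[x^{-1}]]\bigr)\tag{3.5.1}$$
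that defines an isomorphism $[\varpi_\nu]\oplus[-\varpi_\nu]\to W_\nu$. It converges for large $|x|$, uniformly for bounded $\nu$.

**3.6. Proposition.** *Let $p\le5$. There is $\nu_0\in\mathbb Q-\mathbb Z$ such that $W_\nu$ is locally finite on $\mathbb A^{1,\rm an}$ for every $\nu\in\pm\nu_0+\mathbb Z$.*

*Proof.* By 3.5, one non-integral rational value suffices. For $p=3$ take $\nu_0=-1/2$ and use 3.2.

For $p=2,5$ apply 3.4 with
$$x=s+s^{-1},\qquad y=\tfrac12(s-s^{-1}),\qquad\eta=-dy/2y,\qquad S=\{\infty\}.$$
At infinity $y=\pm(x/2-1/x+O(x^{-3}))$. After rescaling $x$ we obtain a locally finite algebraic connection $E$ on $\mathbb A^1$. Near infinity it is meromorphically isomorphic to $[\varpi_\nu]\oplus[-\varpi_\nu]$, where $\nu=-N-1/2\notin\mathbb Z$. It is irreducible, because an algebraic connection of rank one on $\mathbb A^1$ has integral residue at infinity.

Extend $E$ to $\mathbb P^1$ using this diagonal frame. The connection on the determinant has no pole, so the bundle is $\mathcal O(k)\oplus\mathcal O(-k)$ for some $k\ge0$. The connection induces a linear map
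$$\mathcal O(k)\to\mathcal O(-k)\otimes\Omega^1(3\infty)=\mathcal O(1-k).$$
This map is non-zero by irreducibility, so $k=0$.

In a suitable basis, $E$ is therefore a system with matrix
$$\begin{pmatrix}x/2+d_1&u\\ v&-x/2+d_2\end{pmatrix},$$
where $d_1,d_2,u,v$ are constants. Its formal decomposition at infinity is $[\varpi_{uv}+d_1dx]\oplus[-\varpi_{uv}+d_2dx]$. Comparing, we get $d_1=d_2=0$ and $uv\in\nu+\mathbb Z$. In particular $u\ne0$, so $E\cong W_{uv}$. Take $\nu_0=uv$. ∎

## 4. Construction of connections

In this section $p\le5$, $g\ge2$ and $n\ge2$.

**4.1.** *The parameters.* Choose $\omega=(\omega_1,\dots,\omega_n)\in\Lambda^n$ such that the forms $\omega_i-\omega_j$, for $i<j$, have simple zeros, have pairwise disjoint zero sets, and do not vanish at $x_0$. The canonical system has no base points, so these conditions define a non-empty Zariski open subset of $V^n$. Lemma 2.5 therefore allows such a choice.

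Let $P$ be the set of all these zeros, so that $|P|=n(n-1)(g-1)$. Each $a\in P$ determines a pair $i(a)<j(a)$. Choose a local analytic coordinate $z_a$ at $a$ with
$$\omega_{i(a)}-\omega_{j(a)}=z_a\,dz_a .$$

Consider tuples $\gamma=(L_i,\nabla_i)_{1\le i\le n}$ of line bundles of degree zero, with connections having logarithmic poles in $P$. We require that, for some $\nu=(\nu_a)\in\mathbb C_p^P$, the residue of $\nabla_i$ at $a$ is $-\nu_a$ if $i=i(a)$, is $\nu_a$ if $i=j(a)$, and is zero otherwise. These tuples form a connected commutative algebraic group $\mathcal G$. By the residue theorem there is an exact sequence
$$0\to(J^\natural)^n\to\mathcal G\xrightarrow{\ \nu\ }H\to0,$$
where
$$H=\Bigl\{\nu\ :\ \sum_{i(a)=i}\nu_a=\sum_{j(a)=i}\nu_a\ \text{ for all }i\Bigr\}$$
has dimension $|P|-n+1$. We rigidify the $L_i$ at $x_0$, so that $\mathcal G$ carries a universal family.

Let $\mathcal Y\to\mathcal G$ be the $\mathbb G_m^P$-torsor of families of isomorphisms $u_a:L_{j(a)}|_a\to L_{i(a)}|_a$. It is a smooth irreducible variety of dimension $2ng+2|P|-n+1$. Hence
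$$\dim\mathcal Y+n^2-n=(2g-1)n^2+1=\dim R.\tag{4.1.1}$$

Let $\mathcal T\subset\mathcal G(\mathbb C_p)$ consist of the tuples for which every $(L_i,\nabla_i)$ has finite order on $X-P$ and every $\nu_a$ lies in $\pm\nu_0+\mathbb Z$.

**4.2. Lemma.** *The set $\mathcal T$ is Zariski dense in $\mathcal G$. It is stable under translation by torsion points of $(J^\natural)^n$.*

*Proof.* The second assertion is clear. Let $\mathcal T_1$ be the group of tuples that have finite order on $X-P$ and integral $\nu$. It contains the torsion of $(J^\natural)^n$. It maps onto $H\cap\mathbb Z^P$, as one sees from tuples $(\mathcal O(D_i),d)$ with $D_i$ supported on $P$. By 2.4 it is Zariski dense.

For each pair $i<j$, assign the value $\nu_0$ to half of the $2g-2$ zeros of $\omega_i-\omega_j$, and $-\nu_0$ to the other half. This defines a rational point of $H$. A positive multiple of it lifts to $\mathcal T_1$. Since $\mathcal G$ is divisible, the point itself lifts to some $\gamma_0\in\mathcal T$. Then $\mathcal T\supset\gamma_0+\mathcal T_1$. ∎

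**4.3.** *Gluing.* Let $U\subset\mathcal Y^{\rm an}$ be an affinoid domain and let $\varepsilon$ be a new variable. On the universal bundle $L=\bigoplus L_i$ consider
$$\nabla=\bigoplus_i(\nabla_i-\varepsilon^{-2}\omega_i).$$

Fix $a\in P$ and abbreviate $z=z_a$, $i=i(a)$, $j=j(a)$. In local frames, each $\nabla_l$ is its polar part plus a regular term $-h_l\,dz$. Multiplying the frame by $\exp\int_0^zh_l\,dz$ removes that term. By compactness, these exponentials converge on a disc $\Delta_a=\{|z|<r\}$, with $r$ uniform over $U$. We take $r$ so small that the discs are disjoint and miss $x_0$.

Thus, locally on $U$, we have frames $e_1,\dots,e_n$ on $\Delta_a$ in which $\nabla_i$ and $\nabla_j$ are $[\nu_a\,dz/z]$ and $[-\nu_a\,dz/z]$, and the other $\nabla_l$ are trivial. Normalize them by $u_a(e_j)=e_i$ at $a$. With $x=z/\varepsilon$, the connection $\nabla$ on $L_i\oplus L_j$ becomes
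$$\Bigl[\frac{\omega_i+\omega_j}{2\varepsilon^2}\Bigr]\otimes\bigl([\varpi_{\nu_a}]\oplus[-\varpi_{\nu_a}]\bigr).$$

Fix $0<r'<r$. On the annulus $r'<|z|<r$, let $\chi_a$ be the automorphism of $L$ that has matrix $M_{\nu_a}(z/\varepsilon)$ on $(e_i,e_j)$ and fixes the other $e_l$. The pair $(e_i,e_j)$ is unique up to a common factor independent of $z$, so $\chi_a$ is well defined over all of $U$. By 3.5 it is a power series in $\varepsilon/z$. It is analytic for $|\varepsilon|\le\varepsilon_U$, for some $\varepsilon_U>0$, and it equals $1$ at $\varepsilon=0$.

Put $X^\circ=X^{\rm an}-\bigcup_a\{|z_a|\le r'\}$. Glue $L|_{X^\circ}$ to the bundles $L|_{\Delta_a}$, identifying an outer section $Y$ with the inner section $\chi_aY$. Call the resulting bundle $E$. For $\varepsilon\neq0$ the connection $\nabla$ extends from $X^\circ$ to $E$ without poles. Its $(i,j)$ block on $\Delta_a$ is
$$\Bigl[\frac{\omega_i+\omega_j}{2\varepsilon^2}\Bigr]\otimes W_{\nu_a}(z/\varepsilon).\tag{4.3.1}$$

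Moreover, $\varepsilon^2\nabla$ is an $\varepsilon^2$-connection that remains regular at $\varepsilon=0$. There it is the Higgs bundle $\bigoplus(L_i,-\omega_i)$, which is semistable of degree zero. The bundle $E$ is framed at $x_0$. By 2.3 we obtain an analytic map
$$\Phi_U:U\times\{|\varepsilon|\le\varepsilon_U\}\longrightarrow R_{\rm Hod}^{\rm an}.$$
For $y\in U(\mathbb C_p)$ and $\varepsilon\ne0$, write $E(y,\varepsilon)\in R(\mathbb C_p)$ for the corresponding connection.

**4.4. Lemma.** *If $y$ lies above $\gamma\in\mathcal G$ and $\gamma+\varepsilon^{-2}\omega\in\mathcal T$, then $E(y,\varepsilon)$ has global monodromy.*

*Proof.* On $X^\circ$ it is a sum of connections of finite order. On $\Delta_a$ it is the sum of (4.3.1) and connections of the form $[df]$. By 3.6 it is locally finite, and 2.2 applies. ∎

**4.5. Lemma.** *For every $q\geq0$ there is a morphism of schemes*
$$\Phi_q:\mathcal Y\times\operatorname{Spec}\mathbb C_p[\varepsilon]/(\varepsilon^q)\to R_{\rm Hod}$$
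*that induces $\Phi_U$ modulo $\varepsilon^q$ for every $U$.*

*Proof.* Modulo $\varepsilon^q$, the matrices $\chi_a^{\pm1}$ are polynomials in $\varepsilon/z_a$ of degree less than $q$. So $E$ becomes the subsheaf of $L(qP)[\varepsilon]/(\varepsilon^q)$ consisting of the sections $Y$ such that $\chi_aY$ is regular at $a$ for all $a\in P$.

This condition involves only finitely many Taylor coefficients of $z_a$ and of the frames $e_l$. Start from algebraic frames normalized by $u_a$. The Taylor coefficients of $\exp\int h_l\,dz$ are then regular functions on Zariski open subsets of $\mathcal Y$. On these subsets we may therefore replace $\chi_a$ by an algebraic matrix congruent to $1$ modulo $\varepsilon$, without changing the subsheaf.

Hence the condition defines an algebraic vector bundle over the whole parameter scheme. The operator $\bigoplus(\varepsilon^2\nabla_i-\omega_i)$ is algebraic, and it preserves this bundle by 4.3. ∎

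**4.6. Proposition.** *Let $U$ be non-empty and let $\varepsilon\ne0$ be small. The connections $E(y,\varepsilon)$, for $y\in U(\mathbb C_p)$, are not contained in any proper closed $\mathrm{GL}_n$-stable subset of $R$.*

*Proof.* Let $\Psi:U\times\mathrm{GL}_n^{\rm an}\to R^{\rm an}$ send $(y,h)$ to $E(y,\varepsilon)$ with its frame changed by $h$. By (4.1.1) and the irreducibility of $R$, it suffices to show that the fibres of $\Psi$ over $\mathbb C_p$-points have dimension at most $n$.

Suppose $\Psi(y,h)=\Psi(y',h')$, and let $\varphi:E(y,\varepsilon)\to E(y',\varepsilon)$ be the corresponding isomorphism. On $X^\circ$ it has components $L_i\to L'_j$. For $i\ne j$, take a zero $a$ of $\omega_i-\omega_j$. On the annulus about $a$, this component is a horizontal section of
$$\bigl[\pm(z^2/\varepsilon^2+\nu_a+\nu'_a)\,dz/z\bigr].$$
The residues are bounded on $U$, so for small $\varepsilon$ the component vanishes by (2.1.1). Since $X^\circ$ is connected, $\varphi$ is diagonal there.

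On the annulus about $a$, the diagonal component with index $i(a)$ is a non-zero Laurent series $f$ with $zf'=(\nu_a'-\nu_a)f$. Therefore $\nu'-\nu\in\mathbb Z^P$. The analytic map $\nu$ thus takes countably many values on a fibre of $\Psi$, and so it is constant on each irreducible component.

Assume now that $\nu'=\nu$. In the frames of 4.3, $\varphi$ is a constant diagonal matrix on each annulus. Its components therefore extend to isomorphisms $(L_i,\nabla_i)\cong(L'_i,\nabla'_i)$ on $X$. So $y$ and $y'$ lie above the same point of $\mathcal G$, and $\varphi$ is given on $X^\circ$ by some $t\in\mathbb G_m^n$.

Let $\delta$ be the matrix of $\varphi$ on the $(i(a),j(a))$ block. The matrix $M_{\nu_a}\delta M_{\nu_a}^{-1}$ extends analytically over $\Delta_a$, because $\varphi$ does. It is also analytic for $|z|>r'$, including infinity, where its value is $\delta$. It is therefore constant. By (3.5.1), $\delta$ is scalar, which means that $\varphi$ carries $u_a$ to $u'_a$.

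Thus $(y',h')$ is the translate of $(y,h)$ by $t$, for the natural action of $\mathbb G_m^n$ on $\mathcal Y\times\mathrm{GL}_n$. Each irreducible component of the fibre lies in one orbit, and so has dimension at most $n$. ∎

## 5. Proof of the theorems

**5.1.** *Proof of Theorem A(1).* The case $n=1$ follows from 2.4. Let $n\ge2$, and let $Z\subset R$ be the Zariski closure of the connections with global monodromy. It is $\mathrm{GL}_n$-stable. Suppose $Z\ne R$. Let $\mathcal Z$ be the closure of $Z\times\mathbb G_m$ in $R_{\rm Hod}$, and let $\mathcal I$ be its ideal.

If every $\Phi_q$ factored through $\mathcal Z$, the pull-back of $\mathcal I$ by $\Phi_U$ would be divisible by every power of $\varepsilon$. It would then be zero, contrary to 4.6. Let $q\ge0$ be the largest integer such that $\Phi_q$ factors through $\mathcal Z$. The pull-back of $\mathcal I$ by $\Phi_{q+1}$ is $\varepsilon^q\mathcal I_0$, for a non-zero algebraic ideal $\mathcal I_0$ on $\mathcal Y$. Let $\mathcal Y'$ be the complement of its zero set.

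For an affinoid domain $U\subset\mathcal Y'^{\rm an}$, the pull-back of $\mathcal I$ by $\Phi_U$ contains a function $\varepsilon^q(1+\varepsilon f)$ with $f$ bounded. Hence:

(5.1.1) *For all small $\varepsilon\ne0$, no $E(y,\varepsilon)$ with $y\in U(\mathbb C_p)$ belongs to $Z$.*

Since $\omega\in\Lambda^n$, there is a bounded sequence $b_k\in(J^\natural)^n$ such that $p^{-2k}\omega+b_k$ is torsion. By compactness it has a cluster point $b$ in the Berkovich space $\mathcal G^{\rm an}$.

The image $\mathcal G'$ of $\mathcal Y'$ in $\mathcal G$ is non-empty and Zariski open. By 4.2, its translates $\mathcal G'-\tau$ with $\tau\in\mathcal T$ cover $\mathcal G$. Choose $\tau\in\mathcal T$ with $b+\tau\in\mathcal G'^{\rm an}$.

The map $\mathcal Y'\to\mathcal G'$ has sections locally for the Zariski topology, because $\mathcal Y$ is a torsor under a split torus. Take such a section near $b+\tau$, and an affinoid neighbourhood $U\subset\mathcal Y'^{\rm an}$ of its value at $b+\tau$. For infinitely many $k$, the point $b_k+\tau$ lifts to some $y_k\in U(\mathbb C_p)$. By 4.2,
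$$(b_k+\tau)+p^{-2k}\omega\in\mathcal T .$$
By 4.4, $E(y_k,p^k)$ has global monodromy for all large such $k$. This contradicts (5.1.1). ∎

**5.2. Lemma.** *Let $p>2n+1$ and let $E$ be a locally finite connection of rank $n$ on an analytic curve.*

(1) *If an open disc has finite monodromy group, that group is a $p$-group, and every boundary annulus has the same monodromy group.*

(2) *Every closed disc contained in an open disc has an open disc neighbourhood with finite monodromy group.*

*Proof.* (1) By the theorem of Feit and Thompson [FT61], a finite subgroup of $\mathrm{GL}_n$ in characteristic zero has a normal Sylow $p$-subgroup when $p>2n+1$. A disc has no non-trivial connected étale Galois covering of degree prime to $p$ [Ber93, §6.3]. So the monodromy group is a $p$-group.

If a boundary annulus had a smaller group, some quotient of order $p$ would kill that subgroup. The corresponding covering would be split on the annulus. It would then extend to a connected étale covering of $\mathbb P^1$ of degree $p$, which is impossible.

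We record a consequence.

(5.2.1) *Let $W'$ be obtained from a connected curve $W$ by removing finitely many closed discs, which lie in disjoint open discs with finite monodromy. Then $\Gamma(W')=\Gamma(W)$.*

Indeed, by (1), each component of $\widetilde W$ above one of the open discs meets the preimage of $W'$ in a connected set. That preimage is therefore connected.

(2) For a point $\xi$ of the given open disc, let $D_\xi$ be the closed disc with boundary $\xi$ if $\xi$ has type 2 or 3, and let $D_\xi=\{\xi\}$ otherwise. Call $\xi$ *bad* if no open disc containing $D_\xi$ has finite monodromy. The bad points form a closed set. Points of types 1 and 4 are not bad, since they have bases of neighbourhoods consisting of discs.

If bad points exist, compactness gives one with $D_\xi$ minimal. It has a neighbourhood with finite monodromy that is obtained from an open disc $W\supset D_\xi$ by removing finitely many disjoint closed discs properly contained in $D_\xi$. By minimality, (5.2.1) applies. So $\Gamma(W)$ is finite, a contradiction. ∎

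**5.3.** *Proof of Theorem A(2) and the Corollary.* Let $X$ have good reduction. Then $X^{\rm an}$ has a point whose complement is a disjoint union of open discs. Every neighbourhood of this point contains the complement of finitely many closed subdiscs, lying in distinct open discs. For $p>2n+1$, 5.2(2) and (5.2.1) show that every locally finite connection of rank $n$ has finite monodromy.

Now let $p$ and the reduction be arbitrary, and let $n\ge2$. By Jordan's theorem there is a constant $c$ such that every finite subgroup of $\mathrm{GL}_{n^2-1}$ has an abelian subgroup of index at most $c$. Let $X'\to X$ be the finite étale covering defined by the intersection of the open subgroups of index at most $c$ in the algebraic fundamental group.

Let $R^0\subset R$ be the open set where the connection $\operatorname{End}^0E$ of trace-free endomorphisms is irreducible on $X'$. It is non-empty, because a surface group of genus at least two has a Zariski dense representation in $\mathrm{SL}_n(\mathbb C)$.

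Suppose $E\in R^0$ has global monodromy, with group $\Gamma$. The Lie algebra of the Zariski closure of $\operatorname{Ad}\Gamma$ is a $\Gamma$-stable subspace of $\mathfrak{sl}_n$, so it is $0$ or $\mathfrak{sl}_n$. In the first case $\operatorname{End}^0E$ would have finite abelian monodromy on $X'$, and would be reducible. Hence the closure of $\Gamma$ contains $\mathrm{SL}_n$.

In particular, connections with finite monodromy avoid $R^0$, which completes Theorem A(2). Together with 5.1, this also proves the Corollary. ∎

**5.4.** *Proof of Theorem B.* Write $(\alpha,\beta)=N(a,b)$, with $N=p^{-k}$ and $(a,b)\in K$. Apply 3.4 to
$$x=\frac{\prod(s-b_j)}{\prod(s-a_i)},\qquad y=\frac sx,\qquad\eta=-\frac{dC}{2C},\qquad S=\{0,1,\infty\},$$
where $C(s)$ is the monic polynomial whose roots are the critical points. The form $Ny\,dx$ has simple poles at $b_j$, $a_i$ and $\infty$. Its residues are $\beta_j$, $-\alpha_i$ and $\sum\alpha_i-\sum\beta_j$, which are rational.

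The coordinates and trivializations in the proof of 3.4 depend analytically on $(a,b)$, locally on $\Omega_n$. So one lower bound on $|N|$ serves for all of $K$. Enlarging it, we may assume that no $\alpha_i-\beta_j$ is an integer.

The connection $E_N$ has regular singularities. Its local solutions behave like $x^{\beta_j}$ at $0$ and like $x^{\alpha_i}$ at $\infty$. At $x=1$ it has a trivial summand of rank $n-1$. By Levelt's theorem [BH89, Theorem 3.5], a regular connection on $\mathbb P^1-\{0,1,\infty\}$ with these local data is isomorphic to $H(\alpha,\beta)$. For $p=2,5$, Propositions 3.4 and 2.2 now give global monodromy.

Let $p\ge7$, and suppose $E_N$ is locally finite. By its construction, so is Airy's equation on a disc whose radius tends to infinity with $|N|$. By 5.2, applied in rank two, its monodromy group on a slightly smaller disc is a finite $p$-subgroup of $\mathrm{GL}_2$. Such a group is abelian, so the equation is reducible there.

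On a large annulus, however, it is the direct image (3.3.1). This is irreducible, because $[2t^2dt-dt/2t]$ is not isomorphic to its conjugate under $t\mapsto-t$, by (2.1.1). This contradiction proves the theorem. ∎

## A. Appendix: The three finite groups

We prove Lemma 3.1. Take $G$ octahedral for $p=2,3$ and icosahedral for $p=5$. In each case $D$ is a maximal subgroup. It suffices to find $\tau\in G$ that fixes the boundary point $\xi$ of $B$ and moves $B$. Then $G=\langle D,\tau\rangle$ permutes the components of $\mathbb P^{1,\rm an}-\{\xi\}$, and the stabilizer of the component $B$ is $D$.

For $p=2$, use the octahedron with vertices $0,\infty,\pm1,\pm\sqrt{-1}$, and $\tau(z)=(z+1)/(z-1)$. We have $\tau(z)-1=2/(z-1)$ and $|2|=\rho^2$, as required.

For $p=3$ or $5$, realize $G$ as the rotation group of a cube or an icosahedron, respectively. Let $v,v'$ be adjacent vertices. The group contains the half-turn $\tau$ that exchanges them, and the half-turn $\iota$ about the axis perpendicular to both. Choose a stereographic coordinate $s$ with $\iota(s)=-s$ and $s(v)=1$. Then $\tau(s)=\kappa/s$, where
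$$\kappa+\kappa^{-1}=2\cos\angle(v,v')=\begin{cases}2/3,&p=3,\\ 2/\sqrt5,&p=5.\end{cases}$$
In the coordinate $z=(1+s)/(1-s)$, the stabilizer of the axis through $v$ is $D$.

All coefficients are algebraic, so we may view them in $\mathbb C_p$. There $|\kappa+\kappa^{-1}|=\rho^{-2}$. Replacing $s$ by $1/s$ if necessary, we get $|\kappa|=\rho^2$. Since $B=\{|s|>\rho\}$, the element $\tau$ has the required properties. ∎

## B. Appendix: The matrix $M_\nu$

Put $\phi_k(a)=(a)_{2k}/(2^kk!)$ and $F_a(t)=\sum_{k\ge0}\phi_k(a)t^k$. Define
$$M_\nu(x)=\begin{pmatrix}F_{-\nu}(x^{-2})&-x^{-1}F_{1+\nu}(-x^{-2})\\[2pt] \nu x^{-1}F_{1-\nu}(x^{-2})&F_\nu(-x^{-2})\end{pmatrix}.$$
The matrix $M_\nu\cdot\operatorname{diag}\bigl(x^\nu\exp(x^2/4),\,x^{-\nu}\exp(-x^2/4)\bigr)$ is a formal solution of $W_\nu$. Coefficient by coefficient, this follows from
$$(a+2k)\,\phi_k(a)=a\,\phi_k(a+1),\qquad \phi_k(a+1)-\phi_k(a)=(a+2k-1)\,\phi_{k-1}(a+1),$$
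with $a=\mp\nu$. The system has trace zero, so $\det M_\nu=1$. Finally,
$$|\phi_k(a)|\le\bigl(2p\,\max(1,|a|)^2\bigr)^k,$$
which gives the uniform convergence asserted in 3.5.
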